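\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cS}{{\cal S}}
\newcommand{\ep}{\hfill$\blacksquare$\medskip}
\newcommand{\pf}{\noindent{\bf Proof:} }

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Absolutely Stable Time Crystals and a Heating Transition on Nonamenable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study isolated, periodically driven quantum spin systems on infinite graphs of bounded degree. One period consists of a unitary matrix $C$ applied at every site, followed by exchanges of spins between nearby sites. On every nonamenable graph we find a permutation matrix $C$ for which suitable product states oscillate with any prescribed period, at all sites and for all times, under every sufficiently weak few-body perturbation of the Hamiltonian. No disorder, symmetry or dissipation is used, and on Cayley graphs the drive is translation invariant. For another open set of matrices $C$ the same states heat to infinite temperature, so a transition occurs as $C$ varies. Finally, time crystals that withstand all weak time dependent perturbations exist on a graph if and only if it is nonamenable.
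\end{abstract}

\section{Introduction}

A periodically driven many-body system does not conserve energy, and it is expected to heat until its local observables take their infinite temperature values \cite{DR, LDM}. Discrete time crystals are the best known candidates for an exception. In such a system, local observables oscillate forever with a period that is a proper multiple of the period of the drive \cite{KLMS, EBN1}; see the review \cite{Zetal}. Fine tuned examples are easy to write down. The difficulty is {\em absolute stability} \cite{KKS}: the oscillations should survive every weak local perturbation, for an infinite time.

To our knowledge, no isolated system of finite dimensional spins with finite range interactions has been proved to have this property, on any graph. The proposals of \cite{KLMS, EBN1, KKS} assume many-body localization, which requires disorder and is believed to be unstable beyond one dimension \cite{DH}. Prethermalization gives rigorous lifetimes that are very long but finite \cite{ADHH, EBN2}. Other mechanisms continue to be proposed, see e.g. \cite{RR, DHD}. Infinite lifetimes are available for dissipative systems, through Toom's theorem \cite{To, BGHJM, MZYZ}. On expander graphs, static Hamiltonians can have stable nonthermal eigenstates \cite{YNL}, but these are protected by conservation of energy.

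In this paper we construct absolutely stable time crystals on every nonamenable graph of bounded degree, in particular on Bethe lattices and hyperbolic lattices, see Theorem \ref{main}. The Hamiltonian has finite range, and it is translation invariant when the graph is a Cayley graph. The perturbation may depend on position and time, and may couple arbitrarily distant spins. A single drive produces all periods, and indeed all space-time patterns, according to the initial state. The drive depends on a unitary matrix, and we exhibit a second open set of matrices for which the system heats exponentially fast, see Proposition \ref{heat} and Corollary \ref{transition}. We also show that order which is stable in our sense cannot occur on amenable graphs. This determines exactly the graphs that carry it, see Corollary \ref{iff}.

Two limitations should be stated. First, the result on amenable graphs uses perturbations that are not periodic in time. Whether a time crystal on $\Z^d$ can resist all weak perturbations having the period of the drive is not decided here. Second, our order holds for a neighborhood of particular product states in the infinite system, and not for all initial states.

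The method comes from the work of Hamza and Joye \cite{HJ} on a single quantum walker on a tree. Their evolution is a coin matrix followed by a shift, with the coin close to a permutation matrix decorated by arbitrary phases. For a well chosen permutation, the geometry forces a returning path to depart from the permutation at a positive fraction of its steps. Each departure has a small weight, which beats the exponential number of paths, uniformly in time and in the phases. We keep this architecture and this count, but we put a spin in every coin direction. Paths are replaced by histories of sets of defects, and the event to be suppressed is the presence of a defect at a given site.

The permutation we use corrects errors reversibly, and several of its ingredients are known. Restoring a bit by a tree of majority votes goes back to von Neumann \cite{vN}. The closest earlier work is that of Aharonov, Ben-Or, Impagliazzo and Nisan \cite{ABIN}. They showed that noisy reversible circuits can compute reliably with a size exponential in their depth, and not with less. We use their entropy argument in the Appendix. The use of expansion to shrink sets of errors is due to Sipser and Spielman \cite{SS}, and fault tolerance against long range Hamiltonian noise, given fresh ancillas, was obtained in \cite{AKP}. Flows from infinity characterize nonamenability \cite{BW}, and Bartholdi \cite{Ba} used such structures to build cellular automata. The new difficulty is that, on a Cayley graph, no invariant rule lets every site receive through more edges than it sends. The direction of the flow therefore cannot be built into the drive. We store it in the state, where it is corrected along with everything else.

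Section \ref{setup} defines the drives and constructs the permutation. Stability is proved in Section \ref{order} and heating in Section \ref{heating}. Section \ref{graphs} treats an explicit example, amenable graphs, and noisy cellular automata.

\section{General Setup}\label{setup}

Let $G$ be an infinite connected graph with vertex set $V$ and degrees at most $\Delta$. For $F\subset V$, let $\partial F$ be the set of vertices outside $F$ with a neighbor in $F$. The graph is {\em amenable} if there are nonempty finite sets $F_k$ with $|\partial F_k|/|F_k|\to0$, and {\em nonamenable} otherwise. We write $\N=\{0,1,\dots\}$.

Each vertex carries the Hilbert space $\C^N$. States are states on the quasi-local algebra. The normalized trace $\tau$ is the infinite temperature state. An {\em interaction} $W$ is a family of self-adjoint operators $W_X(t)$ supported in the finite sets $X\subset V$. They are piecewise continuous in $t\geq0$, with a common discrete set of jumps. For $\kappa>0$ we set
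\begin{equation}
\|W\|_\kappa=\sup_{x\in V}\sum_{X\ni x}e^{\kappa|X|}\sup_t\|W_X(t)\|.
\end{equation}
This norm involves the cardinality of $X$, but not its diameter. If it is finite, the Dyson series shows that the finite volume evolutions converge, as in \cite[Theorem 6.2.4]{BR}. An initial state $\omega$ then evolves into states $\omega_t$ such that, for local $O$ and away from the jumps,
\begin{equation}\label{heis}
\frac{d}{dt}\,\omega_t(O)=\sum_X\omega_t\big(i[W_X(t),O]\big).
\end{equation}
A {\em drive} is an interaction of period $1$ whose terms have uniformly bounded norms and diameters.

Our drives are built as follows. A {\em port structure} of degree $D$ is an involution $\iota$ of $V\times\{1,\dots,D\}$ that moves vertices a bounded distance. We call $(x,i)$ a port and write $x\cdot i$ for the vertex of $\iota(x,i)$. The operator
\begin{equation}
(Af)(x)=\sum_{i=1}^Df(x\cdot i)
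\end{equation}
is self-adjoint on $l^2(V)$. Each port carries a register $\C^q$, so that $N=q^D$.

Given {\em coins} $C_x\in U(N)$, one period applies $C_x$ at every site $x$, and then the {\em shift}, which exchanges the registers at $(x,i)$ and $\iota(x,i)$ for all ports. This evolution is generated by a drive $H$, which we call a {\em coined drive}. For $0\leq t<1/2$, its terms are one-site operators $h_x$ with $e^{-ih_x/2}=C_x$. For $1/2\leq t<1$, it has one term $f$ for each pair of exchanged registers, with $e^{-if/2}$ equal to the exchange. In both cases we use the principal logarithm.

Let $\beta_s(O)=U(s)OU(s)^*$, where $U(s)$ is the propagator of $H$ from time $0$ to time $s\in[0,1]$. The exchanges act on disjoint pairs of registers. Hence $\beta_s$ maps observables at $x$ to observables supported in
\begin{equation}\label{nbhd}
\Lambda_x=\{x,x\cdot1,\dots,x\cdot D\}.
\end{equation}
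Note that $y\in\Lambda_x$ if and only if $x\in\Lambda_y$.

\begin{lem}\label{ports}
If $G$ is nonamenable, there are a port structure and an integer $m\geq1$ such that
\begin{equation}\label{exp}
\|A\|\leq m,\qquad D\geq9m+4.
\end{equation}
If $G$ is a Cayley graph, $\iota$ can be chosen to commute with translations.
\end{lem}
\pf Give the edges at each vertex distinct labels in $\{1,\dots,\Delta\}$. Let $\iota_1$ exchange the two ends of each edge and fix the unused labels. On a Cayley graph, label by the generators, so that $\iota_1(x,s)=(xs,s^{-1})$. If $A_1$ is the associated operator, then $\Delta-A_1$ is the graph Laplacian. By the Cheeger inequality \cite{Do}, its spectrum is bounded away from zero on a nonamenable graph of bounded degree. Since $A_1$ has nonnegative entries, $\|A_1\|=\rho\Delta$ with $0<\rho<1$.

Now take as ports at $x$ the $D=\Delta^k$ walks of length $k$ from $x$ in this structure, and let $\iota$ reverse the walk. Then $A=A_1^k$, and (\ref{exp}) holds with $m=\lceil\rho^kD\rceil$ for $k$ large. \ep

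Until the end of Section \ref{heating}, $G$ is nonamenable, the port structure satisfies (\ref{exp}), and $q=2^D$. On a Cayley graph, a constant coin $C_x=C$ then gives a translation invariant drive.

\subsection{Stability Criterion}\label{criterion}

Let $p\geq2$. We call a drive $H$, on any graph, an {\em absolutely stable time crystal of period $p$} if the following holds. There are a state $\omega$, constants $c,\kappa,\epsilon>0$, and self-adjoint observables $O_x$ of norm at most $1$, supported within a fixed distance of $x$, such that the evolution under $H+W$ satisfies
\begin{equation}\label{tc}
\omega_n(O_x)\geq c\ \mbox{ if $p$ divides $n$},\qquad \omega_n(O_x)\leq-c\ \mbox{ otherwise},
\end{equation}
for all $x\in V$, all $n\in\N$ and all interactions with $\|W\|_\kappa\leq\epsilon$. This class of perturbations contains the weak periodic ones, but we do not require $W$ to be periodic.

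\subsection{Permutation Coins}\label{perm}

Label the basis of a register by the field $\K$ with $q$ elements. The basis vectors $|w\rangle$ of a site are then labeled by words $w\in\K^D$, and we use the Hamming distance between words.

A {\em message} is a triple $\mu=(\sigma,I,b)$, where $\sigma=\pm1$, the set $I\subset\{1,\dots,D\}$ has at most $m$ elements, and $b\in\K^I$. It tells a site to display $\sigma$ and to send the symbol $b_i$ through each port $i\in I$. There are at most $2\cdot2^Dq^m\leq q^{m+2}$ messages. Assign to them distinct polynomials of degree at most $m+1$ over $\K$, and let $c(\mu)\in\K^D$ list the values of the polynomial at $D$ fixed distinct points. This is a Reed--Solomon code. Distinct codewords are at distance at least $D-m-1\geq8m+3$, so the balls
\begin{equation}
\cB(\mu)=\{w\in\K^D:\ \mbox{dist}(w,c(\mu))\leq3m\}
\end{equation}
are disjoint.

\begin{lem}\label{coin}
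There is a permutation $\pi$ of $\K^D$ such that $\pi(w)_i=b_i$ for every message $\mu=(\sigma,I,b)$, every $w\in\cB(\mu)$ and every $i\in I$.
\end{lem}
\pf For each $\mu$, choose a set $J$ of $3m+1$ indices outside $I$. Let $\cT(\mu)$ consist of the words that equal $b$ on $I$, are arbitrary on $J$, and equal $c(\mu)$ elsewhere. These words are within distance $4m+1$ of $c(\mu)$, so the sets $\cT(\mu)$ are disjoint. Moreover, $|\cB(\mu)|\leq2^Dq^{3m}=|\cT(\mu)|$. Choose injections $\cB(\mu)\to\cT(\mu)$ and extend their union to a permutation. \ep

We define the coin $C_\pi$ by $C_\pi|w\rangle=|\pi(w)\rangle$. With this coin, one period acts on configurations $u\in(\K^D)^V$ as the bijection $\Phi$ given by
\begin{equation}
(\Phi(u)_x)_i=\pi(u_y)_j,\qquad(y,j)=\iota(x,i).
\end{equation}
We identify local functions of $u$ with diagonal observables. If $C_x=\Theta_xC_\pi$, where the $\Theta_x$ are arbitrary diagonal unitary matrices, every such function $g$ satisfies
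\begin{equation}\label{diag}
\beta_1(g)=g\circ\Phi^{-1}.
\end{equation}

The order parameter is $Z_x(u)=Z(u_x)$, where $Z=\sigma$ on $\cB(\sigma,I,b)$. The two signs are taken equally often on these balls and $N$ is even. We can thus extend $Z$ to a function $\K^D\to\{\pm1\}$ with $\tau(Z_x)=0$.

An {\em itinerary} is a family of messages $\mu(x,n)=(\sigma(x,n),I(x,n),b(x,n))$, indexed by $V\times\N$, with the following property. Whenever $i\notin I(x,n+1)$ and $(y,j)=\iota(x,i)$,
\begin{equation}\label{itin}
j\in I(y,n)\qquad\mbox{and}\qquad b_j(y,n)=c(\mu(x,n+1))_i.
\end{equation}
Thus each site is sent all but at most $m$ symbols of its next codeword, although it prescribes at most $m$ symbols itself. Its other ports carry away the record of the errors it has corrected.

\begin{lem}\label{exist}
For every pattern $\xi:V\times\N\to\{\pm1\}$ there is an itinerary with $\sigma=\xi$. If $\xi$ has period $p$ in time, the itinerary can be chosen with period $p$.
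\end{lem}
\pf Let $F\subset V$ be finite and nonempty. Since $\langle1_F,A1_F\rangle\leq m|F|$, some vertex of $F$ has at most $m$ ports leading into $F$. Put this vertex first, remove it, and repeat. We get a total order on $F$ for which the sets
$$I_y=\{j:\ y\cdot j\in F,\ y\cdot j\succeq y\},\qquad y\in F,$$
have at most $m$ elements.

Define $\mu(y,n)$, for all $n$ at once, going from the last vertex of $F$ to the first. Set $\sigma(y,n)=\xi(y,n)$ and $I(y,n)=I_y$. For $j\in I_y$ and $(x,i)=\iota(y,j)$, set $b_j(y,n)=c(\mu(x,n+1))_i$ if $x\succ y$, and $b_j(y,n)=0$ if $x=y$. Use a fixed message outside $F$. This construction preserves periodicity in time.

Suppose that $\Lambda_x\subset F$, $i\notin I_x$ and $(y,j)=\iota(x,i)$. Then $y\prec x$, so $j\in I_y$ and (\ref{itin}) holds. Now let $F$ increase to $V$. There are finitely many messages, so a subsequence converges at every $(x,n)$. Its limit is the required itinerary. \ep

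\section{Stable Order close to a Permutation Coin}\label{order}

Fix an itinerary. A site $x$ is a {\em defect} of the configuration $u$ at time $n$ if $u_x\notin\cB(\mu(x,n))$. For finite $B\subset V$, let $Q^n_B$ be the diagonal projection onto the configurations in which all sites of $B$ are defects at time $n$, with $Q^n_\emptyset=1$.

We follow defects backwards in time. The first lemma says that defects produced by the permutation have four times as many predecessors. The second bounds the weight of the defects produced by the perturbation. Together they take the place of the path count of \cite{HJ}, and we sum over histories by induction on time.

\begin{lem}\label{contract}
Let $\nu$ be a probability measure on configurations with $\nu(Q^n_B)\leq\theta^{|B|}$ for all finite $B$. Then $\nu(Q^{n+1}_B\circ\Phi)\leq(2^D\theta^4)^{|B|}$ for all finite $B$.
\end{lem}
\pf Suppose that all sites of $B$ are defects of $\Phi(u)$ at time $n+1$. Let $B'$ be the set of defects of $u$ at time $n$ among the sites $x\cdot i$, where $x\in B$ and $1\leq i\leq D$.

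For $x\in B$, the word $\Phi(u)_x$ differs from $c(\mu(x,n+1))$ at more than $3m$ indices. More than $2m$ of them lie outside $I(x,n+1)$. For each such index $i$ the site $x\cdot i$ belongs to $B'$, since otherwise Lemma \ref{coin} and (\ref{itin}) would give the correct symbol. Hence $A1_{B'}\geq2m$ on $B$, and
$$4m^2|B|\leq\|A1_{B'}\|^2\leq m^2|B'|.$$
So $Q^{n+1}_B\circ\Phi\leq\sum Q^n_{B''}$, where $B''$ runs over the subsets of cardinality $4|B|$ of a fixed set of at most $D|B|$ sites. There are at most $2^{D|B|}$ terms. \ep

\begin{lem}\label{gronwall}
Let $H$ be any coined drive, let $Q_x$ be one-site projections, and put $Q_B=\prod_{x\in B}Q_x$. Let $0<a\leq1/2$ and assume that
\begin{equation}\label{small}
\|W\|_\kappa\leq\frac1{2(D+1)},\qquad\mbox{where }\ \kappa=(D+1)\ln(1/a).
\end{equation}
If $\omega_t$ evolves under $H+W$ and $\omega_n(Q_B)\leq a^{|B|}$ for all finite $B$, then $\omega_{n+1}(\beta_1(Q_B))\leq(2a)^{|B|}$ for all finite $B$. This holds for every port structure and every $q$.
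\end{lem}
\pf For $s\in[0,1]$, put $p_B(s)=\omega_{n+s}(\beta_s(Q_B))$ and $\theta(s)=a(1+s)$. We prove $p_B\leq\theta^{|B|}$ by induction on $|B|$, the case $B=\emptyset$ being trivial. The contribution of $H$ to (\ref{heis}) cancels against the derivative of $\beta_s$, so
$$p_B'(s)=\sum_X\omega_{n+s}\big(i[W_X(n+s),\beta_s(Q_B)]\big).$$

Let $B_X=\{x\in B:\Lambda_x\cap X\neq\emptyset\}$, so that $|B_X|\leq(D+1)|X|$. By (\ref{nbhd}), the projection $R=\beta_s(Q_{B\setminus B_X})$ is supported outside $X$. It commutes with $W_X$ and with $\beta_s(Q_{B_X})$. Therefore
$$i[W_X,\beta_s(Q_B)]=R\;i[W_X,\beta_s(Q_{B_X})]\;R\leq2\|W_X\|R,$$
and the commutator vanishes if $B_X=\emptyset$. If $B_X\neq\emptyset$, the induction hypothesis and $\theta\geq a$ give
$$\omega_{n+s}(R)\leq\theta^{|B|-|B_X|}\leq\theta^{|B|-1}a^{1-|B_X|}\leq a\,\theta^{|B|-1}e^{\kappa|X|}.$$
Every such $X$ meets $\bigcup_{x\in B}\Lambda_x$, which has at most $(D+1)|B|$ sites. Thus
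$$p_B'\leq2(D+1)\|W\|_\kappa\,|B|\,a\,\theta^{|B|-1}\leq\big(\theta^{|B|}\big)'.$$
Since $p_B(0)\leq\theta(0)^{|B|}$, integration completes the induction. \ep

\begin{thm}\label{main}
Let $G$ be nonamenable, and let $H$ be the coined drive with coins $\Theta_xC_\pi$, for arbitrary diagonal unitary matrices $\Theta_x$. For every pattern $\xi:V\times\N\to\{\pm1\}$ there is a configuration $u^\xi$ with the following property. Let $0<a\leq2^{-D}$, let $W$ be any interaction satisfying (\ref{small}), and let $\omega=\otimes_x\rho_x$ be any product state with $\langle u^\xi_x|\rho_x|u^\xi_x\rangle\geq1-a$ for all $x$. Then the evolution under $H+W$ satisfies
\begin{equation}\label{result}
|\omega_n(Z_x)-\xi(x,n)|\leq2a\qquad\mbox{for all }x\in V,\ n\in\N.
\end{equation}
In particular, $H$ is an absolutely stable time crystal of every period $p\geq2$.
\end{thm}
\pf Take an itinerary from Lemma \ref{exist} and set $u^\xi_x=c(\mu(x,0))$. Let $\cS_n$ be the set of states $\varphi$ with $\varphi(Q^n_B)\leq a^{|B|}$ for all finite $B$. Then $\omega\in\cS_0$.

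Suppose that $\omega_n\in\cS_n$. Let $\nu$ be the probability measure obtained by restricting $\omega_{n+1}\circ\beta_1$ to diagonal observables. Lemma \ref{gronwall} gives $\nu(Q^n_B)\leq(2a)^{|B|}$. By (\ref{diag}) and Lemma \ref{contract},
$$\omega_{n+1}(Q^{n+1}_B)=\nu(Q^{n+1}_B\circ\Phi)\leq(2^{D+4}a^4)^{|B|}\leq a^{|B|}.$$
Hence $\omega_n\in\cS_n$ for all $n$. Finally, $Z_x=\xi(x,n)$ unless $x$ is a defect at time $n$, which gives (\ref{result}). \ep

\begin{rem}
The pattern is retained exactly. Since $2^D\theta^4\leq\theta^3$ for $\theta\leq a$, applying Lemma \ref{contract} $k$ times gives
$$|\omega_n(Z_x\circ\Phi^k)-\xi(x,n+k)|\leq2a^{3^k}.$$
If $\xi$ has period $p$, we take for $k$ a large multiple of $p$. Then $\xi(x,n)$ is read with arbitrarily small error by a local observable that depends neither on $n$ nor on $W$.
\end{rem}

For periodic perturbations, time translation symmetry is broken by exactly periodic states.

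\begin{cor}\label{periodic}
In Theorem \ref{main}, let $W$ have period $1$ and let $\xi$ have minimal period $p\geq1$ in time. Then there is a state $\omega$ satisfying (\ref{result}) such that $\omega_p=\omega$, while $\omega_0,\dots,\omega_{p-1}$ are distinct. There is a continuum of such orbits for each $p$.
\end{cor}
\pf Choose an itinerary of period $p$. The set $\cS_0=\cS_p$ is nonempty, convex and weak-$*$ compact. By the preceding proof, it is invariant under the continuous affine map $\omega\mapsto\omega_p$. Any limit point of the Ces\`aro means of an orbit is a fixed point. Since $2a<1$, (\ref{result}) recovers $\xi$ from the orbit of this fixed point. So its minimal period is $p$, and different patterns give different states. \ep

\begin{cor}\label{open}
The bound (\ref{result}) holds, with $W=0$, for every coined drive such that $\|C_x-\Theta_xC_\pi\|\leq\epsilon_0=a^{D+1}/(8D+8)$ for all $x$.
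\end{cor}
\pf Write $C_x=\Theta_xC_\pi e^{-iK_x}$ with $K_x$ self-adjoint and $\|K_x\|\leq2\epsilon_0$. Let $h_x$ generate $\Theta_xC_\pi$ as in Section \ref{setup}. Adding the one-site terms $2e^{-ith_x}K_xe^{ith_x}$ for $0\leq t<1/2$, repeated periodically, turns this coin into $C_x$. These terms satisfy (\ref{small}). \ep

\section{Heating for Scrambling Coins}\label{heating}

We now show that most coins behave in the opposite way. As $q=2^D$, each register has a basis of $q^2$ self-adjoint Pauli matrices. A {\em string} $P$ is a tensor product of such matrices over the ports, and $|P|<\infty$ denotes the number of factors different from $1$. For $C\in U(N)$, let
\begin{equation}
s(C)=\max_{P,\psi}|\langle C\psi,PC\psi\rangle|.
\end{equation}
Here $P\neq1$ runs over the strings at one site, and $\psi=\psi_1\otimes\dots\otimes\psi_D$ over the unit product vectors. We call $C$ {\em scrambling} if $s(C)<q^{-2m-2}$. The next lemma is a net argument of the kind used in \cite{HLW}.

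\begin{lem}\label{haar}
The scrambling coins form an open set of Haar measure at least $1-e^{-q^2}$.
\end{lem}
\pf The set is open because $s$ is continuous. Fix $P$ and $\psi$, and let $C$ be Haar distributed. The eigenvalues $\pm1$ of $P$ have equal multiplicities, so $\langle C\psi,PC\psi\rangle$ has density proportional to $(1-y^2)^{N/2-1}$ on $[-1,1]$. Its moment of order $2k$ is $(2k-1)!!/\prod_{j=1}^k(N+2j-1)$, which is at most that of a Gaussian of variance $1/N$. Hence its modulus exceeds $t$ with probability at most $2e^{-Nt^2/2}$. Take $t=q^{-2m-3}$. By (\ref{exp}), $Nt^2=q^{D-4m-6}\geq q^3$.

The unit sphere of $\C^q$ has a $t/D$-net with at most $(3D/t)^{2q}\leq q^{2q(2m+4)}$ points. The number of pairs $(P,\psi)$ with all $\psi_i$ in this net is at most $q^{2qD^2}\leq e^{q^2}$, because $2D^3\leq2^D$ for $D\geq13$. Replacing any $\psi$ by a nearest product of net points changes the expectation by at most $2t$. Therefore $s(C)\leq3t<q^{-2m-2}$, outside a set of measure at most $2e^{q^2-q^3/2}\leq e^{-q^2}$. \ep

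\begin{prop}\label{heat}
Suppose that all coins $C_x$ are scrambling and that $\omega$ is a product state over the registers. Then, under the coined drive, $|\omega_n(P)|\leq q^{-n}$ for every string $P\neq1$ and every $n\geq1$. In particular, $\omega_n(O)\to\tau(O)$ exponentially fast for every local $O$.
\end{prop}
\pf We expand in paths of strings, as in \cite{AGLLV}. In the Heisenberg picture, one period maps $P$ to $\alpha(P)$, obtained by first permuting the factors of $P$ by $\iota$ and then conjugating each site by its coin. With $P_0=P$,
\begin{equation}\label{paths}
\omega_n(P)=\sum_{P_1,\dots,P_{n-1}}\ \prod_{k=1}^{n-1}\tau\big(P_k\,\alpha(P_{k-1})\big)\ \omega\big(\alpha(P_{n-1})\big).
\end{equation}
For $1\leq k\leq n$, let $B_k$ be the set of sites at which the permuted string $P_{k-1}$ is nontrivial, and let $v_k=|B_k|$. Conjugation by a coin preserves the identity and the trace. So, in a nonzero term, $P_k$ is nontrivial exactly at the sites of $B_k$, and all $v_k\geq1$.

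The $k$-th factor in (\ref{paths}) is a product of $v_k$ numbers, each of modulus at most $q^{-2m-2}$. For $k<n$, this follows by computing the trace at each site in a product eigenbasis of $P_k$. For $k=n$, it follows because $\omega$ is, at each site, a mixture of product vectors.

Every port at which $P_k$ is nontrivial leads from $B_k$ to $B_{k+1}$. Hence
$$|P_k|\leq\langle1_{B_k},A1_{B_{k+1}}\rangle\leq\frac m2(v_k+v_{k+1}),\qquad\mbox{so that}\qquad\sum_{k=1}^{n-1}|P_k|\leq m\sum_{k=1}^nv_k.$$
The modulus of a term of (\ref{paths}) is therefore at most
$$\prod_{k=1}^nq^{-(2m+2)v_k}\leq q^{-n}\prod_{k=1}^{n-1}q^{-v_k}q^{-2|P_k|}.$$
The string $P_{k-1}$ determines $B_k$, and the sum of $q^{-2|P_k|}$ over the strings supported in $B_k$ is at most $2^{Dv_k}=q^{v_k}$. Summing successively over $P_{n-1},\dots,P_1$ gives the result. \ep

Basis states are products over the registers. Corollary \ref{open}, Lemma \ref{haar} and Proposition \ref{heat} thus yield two open regimes in the connected group $U(N)$.

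\begin{cor}\label{transition}
Consider the coined drive with constant coin $C$, started in the configuration $u^\xi$ with $\xi(x,n)=(-1)^n$. On one nonempty open set of coins, $(-1)^n\omega_n(Z_x)\geq1-2^{1-D}$ for all $x$ and $n$. On another, $\omega_n$ converges to the infinite temperature state.
\end{cor}

\section{Dependence on the Graph}\label{graphs}

\subsection{The Tree of Degree Four}

The dimension $N$ used above is large. If one wants a single pattern and allows a preferred direction, four qubits per site suffice. The following example is a reversible majority tree in the spirit of \cite{vN, ABIN}, run periodically.

Fix an end of the regular tree of degree four. Each vertex then has a parent, reached through port $0$, and three children, reached through ports $1,2,3$. Put a qubit on each port. With sums taken modulo $2$, use the coin
\begin{equation}
(w_0,w_1,w_2,w_3)\mapsto\big(1+\mbox{maj}(w_1,w_2,w_3),\ w_1+w_2,\ w_1+w_3,\ w_0\big).
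\end{equation}
This is a permutation, since the two middle entries determine $(w_1,w_2,w_3)$ up to complementation, and complementation changes the majority. Let $Z=(-1)^{{\rm maj}(w_1,w_2,w_3)}$.

\begin{prop}
Start with all qubits equal to $0$. If $\|W\|_\kappa\leq1/10$ for $\kappa=5\ln12$, then $(-1)^n\omega_n(Z_x)\geq5/6$ for all $x$ and $n$.
\end{prop}
\pf Call $x$ a defect at time $n$ if $Z_x\neq(-1)^n$. Under the permutation dynamics, a defect at time $n+1$ has at least two children that were defects at time $n$. Different sites have different children, so Lemma \ref{contract} holds with $3\theta^2$ in place of $2^D\theta^4$. For $a=1/12$ we have $3(2a)^2=a$, and the proof of Theorem \ref{main} applies with $D=4$. \ep

\subsection{Amenable Graphs}

On an amenable graph, the entropy produced by a random perturbation cannot be carried away. The following statement is proved in the Appendix.

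\begin{thm}\label{amen}
Let $F_k\subset V$ be finite sets with $|\partial F_k|/|F_k|\to0$. For every $N\geq2$, every drive $H$ and all $\kappa,\epsilon>0$, there are $\gamma\in(0,1)$ and a random interaction with $\|W\|_\kappa\leq\epsilon$ such that the following holds. For every initial state, every $n$, and all observables $O_x$ of norm at most $1$ supported within distance $r_0$ of $x$, the evolution under $H+W$ satisfies
\begin{equation}\label{decay}
\limsup_{k\to\infty}\frac1{|F_k|}\sum_{x\in F_k}\big|\E\,\omega_n(O_x)-\tau(O_x)\big|\leq K(1-\gamma)^{n/2},
\end{equation}
where $K$ depends only on $\Delta$, $N$ and $r_0$.
\end{thm}

\begin{cor}\label{iff}
For an infinite connected graph $G$ of bounded degree, the following are equivalent:
\begin{itemize}
\item[i)] $G$ is nonamenable;
\item[ii)] for some $N$ and some $p\geq2$, $G$ carries an absolutely stable time crystal of period $p$;
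\item[iii)] with one qubit per vertex, $G$ carries a drive that is an absolutely stable time crystal of every period $p\geq2$.
\end{itemize}
\end{cor}
\pf Clearly iii) implies ii). If ii) holds, then (\ref{tc}) gives $\E\,\omega_n(O_x)-\E\,\omega_{n+1}(O_x)\geq2c$ for all $x$, all multiples $n$ of $p$, and every random interaction with $\|W\|_\kappa\leq\epsilon$. For large $n$ this is incompatible with (\ref{decay}), so i) holds.

Assume i). The drive of Theorem \ref{main} uses $L=D^2$ qubits per site. By nonamenability, there is a radius $r$ such that the $r$-neighborhood of every finite $F$ has at least $L|F|$ vertices. Hall's marriage theorem gives an injection $V\times\{1,\dots,L\}\to V$ of displacement at most $r$. Combining it with $x\mapsto(x,1)$, the Schr\"oder--Bernstein construction gives a bijection of displacement at most $r$.

Relabel the qubits by this bijection. The drive keeps a finite range, and $Z_x$ is supported within distance $r$ of $x$. A perturbation of norm $\epsilon$ in the new labeling has norm at most $L\epsilon$ in the old one. Hence iii) holds. \ep

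\subsection{Noisy Reversible Cellular Automata}

On $\Z^d$, a reversible cellular automaton subject to positive additive noise converges to the uniform Bernoulli measure from every initial condition \cite{MST, Ta}. This fails on every finitely generated nonamenable group. On its Cayley graph, the map $\Phi$ of Section \ref{perm} is a reversible cellular automaton. After each step, replace the word at each site, independently with probability $\eta$, by a uniformly random word.

\begin{prop}
For $0<\eta\leq2^{-D}$, this Markov chain has a continuum of stationary measures, and periodic orbits of measures of every minimal period.
\end{prop}
\pf Let $a=2^{-D}$ and fix a periodic itinerary. If $\nu(Q^n_B)\leq(2a)^{|B|}$ for all $B$, then Lemma \ref{contract} gives the bound $a^{|B|}$ after applying $\Phi$. The noise raises it to at most $\sum_{B'\subset B}a^{|B'|}\eta^{|B\setminus B'|}\leq(2a)^{|B|}$. Since $4a<1$, we conclude as in Corollary \ref{periodic}. \ep

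\appendix
\section{Proof of Theorem \ref{amen}}

We first show that small one-site kicks are admissible perturbations. Suppose that the terms of $H$ involve at most $r$ sites and have diameter at most $\ell$. Let $J=\sup_x\sum_{X\ni x}\sup_t\|H_X(t)\|$, and define $\beta_t$ from $H$ as in Section \ref{setup}.

Let $K_x$ be self-adjoint and supported at $x$. The term of order $k$ in the Dyson series of $\beta_t(K_x)$ is a sum of integrated nested commutators. Each of them is supported in at most $1+kr$ sites, all within distance $k\ell$ of $x$. The sum of their norms is at most
\begin{equation}\label{dyson}
\|K_x\|\,\frac{(2Jt)^k}{k!}\prod_{j=0}^{k-1}(1+jr)\leq\|K_x\|(2Jrt)^k.
\end{equation}
Choose $t_0\in(0,1)$ with $2Jrt_0\,e^{\kappa r}(\Delta+1)^\ell\leq1/2$. Given one-site operators $K_{x,n}$ of norm $\theta$, set
$$W(n+t)=t_0^{-1}\sum_x\beta_t(K_{x,n})\quad\mbox{for }0\leq t<t_0,\qquad W(n+t)=0\quad\mbox{for }t_0\leq t<1,$$
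decomposed into local terms by the Dyson series. A ball of radius $k\ell$ has at most $(\Delta+1)^{k\ell}$ vertices, so (\ref{dyson}) gives $\|W\|_\kappa\leq2e^\kappa\theta/t_0$. We fix $\theta\in(0,1]$ such that this is at most $\epsilon$.

Pass to the interaction picture in any finite volume. The evolution under $H+W$ from time $n$ to time $n+1$ is then seen to be the product of the kicks $e^{-iK_{x,n}}$, followed by one period of $H$. This remains true in the infinite volume limit.

Let the $K_{x,n}$ be independent, each equal to $\theta$ times the projection onto a uniformly random unit vector. The averaged kick commutes with all unitary conjugations. It is therefore the depolarizing map $\rho\mapsto(1-\gamma)\rho+\gamma\,\mbox{tr}(\rho)/N$. Taking its trace as a linear map, we find
$$1-\gamma=\frac{|N-1+e^{-i\theta}|^2-1}{N^2-1}\in(0,1).$$

Next, restrict the drive and the initial state to a finite set $F$. We follow the entropy argument of \cite{ABIN}. For a density matrix $\rho$ on $F$ and $Y\subset F$, let $d_Y(\rho)=|Y|\ln N-S(\rho_Y)$, where $S$ is the von Neumann entropy. Depolarizing all sites replaces $\rho$ by the average of the states $\rho_Y\otimes\tau_{F\setminus Y}$, where $Y$ contains each site independently with probability $1-\gamma$. Order the sites of $F$. The chain rule for conditional entropies and strong subadditivity \cite{LR} give
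$$d_Y(\rho)=\sum_{x\in Y}\big(\ln N-S(x\,|\,Y_{<x})\big)\leq\sum_{x\in Y}\big(\ln N-S(x\,|\,F_{<x})\big).$$
The average of the right side over $Y$ is $(1-\gamma)d_F(\rho)$. By concavity of $S$, the averaged kicks thus multiply $d_F$ by at most $1-\gamma$, while the drive preserves it. The averaged state $\rho_n$ after $n$ periods satisfies
\begin{equation}\label{ent}
d_F(\rho_n)\leq(1-\gamma)^n|F|\ln N.
\end{equation}

Let $Y_x$ be the ball of radius $r_0$ around $x$. These balls can be divided into $M=(\Delta+1)^{2r_0}$ families of disjoint balls. Subadditivity of $S$ gives $\sum_{Y_x\subset F}d_{Y_x}\leq Md_F$. Pinsker's inequality gives $|\mbox{tr}(\rho_nO_x)-\tau(O_x)|^2\leq2d_{Y_x}(\rho_n)$. By (\ref{ent}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{fin}
\frac1{|F|}\sum_{x:\,Y_x\subset F}|\mbox{tr}(\rho_nO_x)-\tau(O_x)|\leq\sqrt{2M\ln N}\,(1-\gamma)^{n/2}.
\end{equation}

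It remains to remove the restriction to $F$, with $n$ fixed. Divide $[0,n]$ into finitely many intervals of length at most $t_0$, with the integers among their endpoints. On each interval, the Dyson series of $H$ for an observable with support of bounded size converges uniformly, as in (\ref{dyson}). Its terms up to any given order are the same in $F$ and in $V$ when the support is far enough from $V\setminus F$. The kicks do not enlarge supports. Hence, for each $\delta>0$, there is $R\geq r_0$, independent of $x$ and $F$, such that
$$|\E\,\omega_n(O_x)-\mbox{tr}(\rho_nO_x)|\leq\delta\qquad\mbox{whenever }\mbox{dist}(x,V\setminus F)>R.$$
At most $(\Delta+1)^R|\partial F|$ sites of $F$ violate this condition. Take $F=F_k$ in (\ref{fin}), let $k\to\infty$, and then let $\delta\to0$. This proves (\ref{decay}). \ep

\end{document}
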